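# An explicit capacity bound for the excess charge of atoms and molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the many-electron Coulomb Hamiltonian with $q$ spin states, we bound the excess charge by an explicit multiple of the Newtonian capacity of a neighbourhood of the nuclei. In particular, an atom binds at most $Z+3\cdot10^{18}q$ electrons. For a molecule the bound is at most linear in its diameter, however many nuclei it contains. Ground states at threshold are included. We also bound the ionization energy of every neutral molecule by an explicit universal constant.

## 1. Introduction

Fix nuclei of charges $Z_1,\dots,Z_M>0$ at distinct points $R_1,\dots,R_M\in\mathbb R^3$. Put $Z=\sum Z_\alpha$ and $V(x)=\sum Z_\alpha|x-R_\alpha|^{-1}$. On $\bigwedge^nL^2(\mathbb R^3;\mathbb C^q)$ let
$$H_n=\sum_{j=1}^n\Big(-\tfrac12\Delta_j-V(x_j)\Big)+\sum_{i<j}\frac1{|x_i-x_j|},\qquad E_n=\inf\operatorname{spec}H_n,$$
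with $H_0=E_0=0$. We say that $N$ electrons are *strictly bound* if $E_N<E_{N-1}$.

### Previous results

Lieb [5] proved that binding requires $N<2Z+M$. For atoms with $q=2$, asymptotic neutrality was proved in [6], and $N\le Z+O(Z^{5/7})$ in [3, 10]. Nam [7] obtained the explicit bound $N<1.22Z+3Z^{1/3}$. Hundertmark, Pattakos and Schulz [4] showed that strict binding implies
$$N<1.1185\,Z+4Z^{1/3}\qquad(Z\ge4).\tag{1}$$

The ionization conjecture asserts that $N\le Z+CM$. Solovej [11] proved it for atoms in Hartree–Fock theory. For the Schrödinger operator, the strongest result is in a September 2026 preprint of OpenAI [8]: if $q=2$ and all $Z_\alpha\ge1$, then strict binding implies $N\le Z+CM$ with an unspecified universal $C$. That preprint also bounds the ionization energy and the radius of neutral atoms above and below.

### New results

Let $\operatorname{cap}$ denote Newtonian capacity, normalized so that a ball of radius $r$ has capacity $r$.

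**Theorem 1.** *Let $a=1/(300q)$, $K=\bigcup_\alpha\overline B(R_\alpha,a)$ and $C_q=8\cdot10^{20}q^2$.*

*(a) If $E_N$ is an eigenvalue of $H_N$, then*
$$N\le Z+C_q\operatorname{cap}(K).$$

*(b) If $N\ge Z$, then $E_{N-1}-E_N\le C_q$.*

Capacity is monotone and subadditive. So if the nuclei lie in a ball of radius $D$, part (a) gives
$$N-Z\le\min\big\{3\cdot10^{18}\,qM,\ \ 3\cdot10^{18}\,q+C_qD\big\}.$$

This goes beyond [4] and [8] in four ways.

1. **The constant is explicit.** For an atom with $q=2$ and any $Z>0$, we get $N\le Z+6\cdot10^{18}$.
2. **Capacity replaces the number of nuclei.** For a cluster of diameter $O(M^{1/3})$, the excess charge is $O(M^{1/3})$, where [8] gives $O(M)$.
3. **The hypotheses are weaker.** We allow ground states with $E_N=E_{N-1}$, arbitrary positive charges, and any $q$. The linear dependence on $q$ for atoms is optimal. Indeed, for $q=\lceil2Z+1\rceil$ the energies $E_n$ with $n\le q$ are the bosonic ones, and large bosonic atoms have excess charge at least $cZ$ [1].
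4. **The ionization energy is bounded for all neutral molecules**, uniformly in the number, charges and positions of the nuclei.

The constants are very large, and Theorem 1 is numerically weaker than (1) for physical $Z$. In Section 6, a short separate argument lowers the coefficient $1.1185$ in (1) to $1.1$ for every $Z\ge4$.

### Method

Consider the total electrostatic potential, viewed as a multiplication operator:
$$\phi_n(y)=V(y)-\sum_{j=1}^n|y-x_j|^{-1}.$$
We bound the energy that a positive or negative classical test charge at $y$ can gain (Propositions 2 and 3). In both cases we minimize jointly over the state and over $y$, and then compare with spherical means.

The plan of deducing a charge bound from two-sided potential bounds follows Benguria and Lieb's work on Thomas–Fermi–von Weizsäcker theory [2]. Electrons are removed with the Benguria–Lieb multiplier method [5], and Section 4 uses a Keller–Osserman barrier. The reduction to $E_{N+1}=E_N$ and the insertion of trial electrons into a hole also appear in [8]. The proof of Theorem 1 uses no result of [4] or [8].

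## 2. Standard facts

Operator inequalities are meant as quadratic forms on $H^1$. For a normalized state $\Psi$, the symbols $\mathbb E$ and $\mathbb P$ refer to the probability density $|\Psi|^2$.

By the HVZ theorem, $E_n\le E_{n-1}$. If the inequality is strict, $E_n$ is an eigenvalue with exponentially decaying eigenfunctions [9]. By [5], $E_n=E_{n-1}$ for all large $n$.

We use Hardy's inequality $-\Delta\ge\frac14|x|^{-2}$. We also use the hydrogen bound, which extends to several centres by convexity:
$$-\kappa\Delta-\sum_i\frac{Q_i}{|x-y_i|}\ge-\frac{(\sum_i Q_i)^2}{4\kappa}\qquad(\kappa>0,\ Q_i\ge0).\tag{2}$$

Let $\mathcal H$ be $-\frac12\Delta$ plus a permutation-symmetric potential. Suppose $\Psi$ minimizes its form, with minimum $m$, among normalized antisymmetric functions in $H^1_0(B^n)$, where $B$ is a ball or $\mathbb R^3$. Let $f_i$ be finitely many real bounded Lipschitz functions with $\sum f_i^2$ symmetric. Testing the eigenvalue equation with $\sum f_i^2\Psi$ gives the IMS identity
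$$\sum_i\langle f_i\Psi,(\mathcal H-m)f_i\Psi\rangle=\tfrac12\,\mathbb E\sum_i|\nabla f_i|^2.\tag{3}$$

Finally, let $|x|=r$. The means of $|z-x|^{-1}$ and $|z-x|^{-2}$ over the sphere $|z|=\ell$ are $r^{-1}-Y_\ell(r)$ and $r^{-2}+W_\ell(r)$, where
$$Y_\ell(r)=\Big(\frac1r-\frac1\ell\Big)_+,\qquad W_\ell(r)=\frac1{2r\ell}\ln\frac{r+\ell}{|r-\ell|}-\frac1{r^2}.$$
Factoring $r^{-2}-\ell^{-2}$ and expanding the logarithm give
$$Y_\ell\le\tfrac\ell2(r^{-2}-\ell^{-2})_+,\qquad W_\ell\ge-(r^{-2}-\ell^{-2})_+,\qquad W_\ell\ge\frac{\ell^2}{3r^4}\ \text{ for }r\ge\ell.\tag{4}$$

## 3. A positive test charge

Set
$$k=4\cdot10^6q,\qquad s=\frac1{400k},\qquad\mu=\frac{51}{s^2}<1.31\cdot10^{20}q^2.$$
Let $b_n(y)$ be the sum of the $\min(k,n)$ largest of the numbers $|y-x_j|^{-2}$, and define
$$\mathcal H_n(y)=H_n+6\phi_n(y)-6s\,b_n(y).$$

**Proposition 2.** *For $n\ge1$ and $y\notin\{R_\alpha\}$,*
$$\mathcal H_n(y)\ge\min\{E_n,\ E_{n-1}-6\mu\}.\tag{5}$$
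*Consequently, for all $n\ge0$,*
$$H_n+6\phi_n(y)\ge E_n-6\mu.\tag{6}$$

The idea is that the term $b_n$ draws a minimizing $y$ into a group of electrons. Removing one of these electrons shows that they have little kinetic energy, which contradicts the Pauli principle. The charge $6$ is a Harnack constant.

*Proof.* Inequality (6) is trivial for $n=0$, and for $n\ge1$ it follows from (5). So we assume (6) for $n-1$ and suppose that (5) fails for $n$.

### Step 0. A minimizer

By density, there is a ball $B$ such that
$$m:=\inf_{y,\Psi}\langle\Psi,\mathcal H_n(y)\Psi\rangle<\min\{E_n,\ E_{n-1}-6\mu\}.$$
Here $y$ ranges over $\mathbb R^3\setminus\{R_\alpha\}$, and $\Psi$ over normalized antisymmetric functions in $H_0^1(B^n)$.

Since $6s<1/8$, Hardy's inequality shows that $m$ is finite. It also shows that $\|\Psi_i\|_{H^1}$ and $V(y_i)$ are bounded along a minimizing sequence $(y_i,\Psi_i)$. The $y_i$ are bounded, since otherwise $m\ge E_n$.

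Pass to a subsequence with $y_i\to y$ and $\Psi_i\to\Psi$, weakly in $H^1$ and strongly in $L^2$. All Coulomb terms then converge, by Hardy's inequality. After translating each variable by $y_i$, the remaining terms are the fixed nonnegative form $-\frac12\Delta-6s\,b_n(0)$, which is weakly lower semicontinuous. Thus $(y,\Psi)$ attains $m$.

Take this $y$ as the origin, and write $r_j=|x_j|$.

### Step 1. Removing one electron

We claim that, on functions antisymmetric in the variables other than the $j$th,
$$\mathcal H_n(0)-m\ \ge\ -\tfrac12\Delta_j+\mu-\sum_{|R_\alpha|<2r_j}\frac{Z_\alpha}{|x_j-R_\alpha|}-\sum_{i:\,r_i<2r_j}\frac6{r_i}-6s\,b_n(0).\tag{7}$$

Fix $x=x_j\neq0$, and let $H'$ and $\phi'$ denote $H_{n-1}$ and $\phi_{n-1}$ in the other variables. Then
$$H_n+6\phi_n(0)=-\tfrac12\Delta_j+H'+6\phi'(0)-\phi'(x)-6/r_j.$$

For $p\in B(0,2r_j)$, let $P_p$ be the harmonic measure of this ball at $p$. Let $g$ be its Green function, extended by zero. Then
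$$|p-x'|^{-1}=\int|z-x'|^{-1}dP_p(z)+g(p,x'),\qquad0\le g(p,x')\le|p-x'|^{-1}.$$
Poisson's formula gives $dP_x/dP_0=6r_j^3/|x-z|^3\le6$. Hence $Q=6P_0-P_x$ is a positive measure of mass $5$. Dropping nonnegative terms, we obtain
$$6\phi'(0)-\phi'(x)\ge\int\phi'\,dQ-\sum_{|R_\alpha|<2r_j}\frac{Z_\alpha}{|x-R_\alpha|}-\sum_{i\ne j,\ r_i<2r_j}\frac6{r_i}.$$

The measure $Q$ depends only on $x$, so the induction hypothesis yields
$$H'+\int\phi'\,dQ=\tfrac16H'+\tfrac16\int\big(H'+6\phi'(z)\big)\,dQ(z)\ge E_{n-1}-5\mu>m+\mu.$$
This proves (7).

### Step 2. Choosing a length scale

Define
$$t_*=\sup\Big\{t\in(0,s]:\ t\sum_{|R_\alpha|<5t/2}Z_\alpha\le\tfrac1{10}\Big\}.$$
The function of $t$ in this condition is nondecreasing, left-continuous, and zero for small $t$. So $t_*>0$, the condition holds for all $t\le t_*$, and
$$t_*<s\quad\Longrightarrow\quad t_*\sum_{|R_\alpha|\le5t_*/2}Z_\alpha\ge\tfrac1{10}.\tag{8}$$

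Let $I$ index the $\min(k,n)$ electrons nearest the origin; ties form a null set. Put $L=k^{-1}\sum_{j\in I}r_j$ if $n\ge k$, and $L=\infty$ otherwise. In the first case $|\nabla L|^2=1/k$ almost everywhere. Set $\lambda=\min(L/3,t_*)$.

Let $\eta=\ln(10/9)$. Let $\xi(v)=\sqrt{2/\eta}\,\sin(\pi v/\eta)$ on $[0,\eta]$, and $\xi=0$ elsewhere. For $0<t<t_*$ define
$$F_t=\xi\big(\ln(\lambda/t)\big).$$
This is a bounded symmetric Lipschitz function, and it vanishes unless $0.9\lambda<t<\lambda$. Since $\pi^2/(9\eta^2)<100$,
$$\int_0^{t_*}F_t^2\,\frac{dt}t=1,\qquad\int_0^{t_*}t^2|\nabla F_t|^2\,\frac{dt}t\le\frac{100}k\,\mathbf 1_{\{L<3t_*\}}.\tag{9}$$

On the support of $F_t$ we have $L\ge3t$. Therefore, on this support, *every electron with $r_j<3t$ belongs to $I$.*

In Steps 3–5 we fix $t$ and write $F=F_t$, $\Phi=F\Psi$ and $u_j=r_j/t$.

### Step 3. Moving the test charge

By the definition of $m$, we have $\langle\Phi,(\mathcal H_n(z)-m)\Phi\rangle\ge0$ for every $z$. At $z=0$ this expression equals $\frac12\mathbb E|\nabla F|^2$, by (3). Also $b_n(z)\ge\sum_{j\in I}|z-x_j|^{-2}$, with equality at $z=0$. Averaging over $|z|=\ell$, where $\ell\le3t$, gives
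$$6\,\mathbb E\,F^2\Big[\sum_{j\in I}\big(sW_\ell(r_j)-Y_\ell(r_j)\big)+\sum_\alpha Z_\alpha Y_\ell(|R_\alpha|)\Big]\le\tfrac12\mathbb E|\nabla F|^2.$$

Add the case $\ell=t$ to $\frac1{200}$ times the case $\ell=3t$, and multiply by $t^2/(6s)$. Since $t\le s$, we obtain
$$\mathbb E\,F^2\Big[\sum_{j\in I}A(u_j)+\nu_t\Big]\le34k\,t^2\,\mathbb E|\nabla F|^2,\tag{10}$$
where
$$A=W_1-Y_1+\tfrac1{200}(W_3-Y_3),\qquad\nu_t=2kt^2\sum_\alpha Z_\alpha Y_{3t}(|R_\alpha|)\ge0.$$
By (4) and the inequality $u^{-2}-\frac19\le\frac94u^{-4}$,
$$A(u)\ge0.3\,u^{-4}\quad(u\ge1),\qquad A(u)\ge1.5-1.5125\,u^{-2}\quad(u<1).\tag{11}$$

### Step 4. The local kinetic energy

Let $\chi(u)=\frac1{10}\sinh(5-4u)$ for $0\le u\le5/4$, and $\chi=0$ beyond. Then $\chi^2\le55.1$. Put $\chi_j=\chi(u_j)$, and apply (3) with $f_j=\chi_jF$.

For the right side of (3), use
$$|\nabla(\chi_jF)|^2\le\tfrac54t^{-2}F^2\chi'(u_j)^2+\chi_j^2\big(|\nabla F|^2+4|\nabla_jF|^2\big).$$
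On the support of $F$, at most $k$ of the $\chi_j$ are nonzero. So the last terms sum to at most $55.1(k+4)|\nabla F|^2\le56k|\nabla F|^2$.

For the left side of (3), use (7). Where $\chi_jF\ne0$ we have $2r_j<5t/2$. The last two terms of (7) are then at least $-6\sum_{i\in I}v(r_i)$, where $v(r)=r^{-1}+sr^{-2}$. Both $\chi^2$ and $v$ are nonincreasing, so Chebyshev's sum inequality gives
$$\sum_{j\in I}\chi_j^2\sum_{i\in I}v(r_i)\le k\sum_{j\in I}\chi_j^2\,v(r_j).$$
After summing over $j$, we may therefore replace the right side of (7) by the one-body operator
$$-\tfrac12\Delta_j+\mu-\sum_{|R_\alpha|<5t/2}\frac{Z_\alpha}{|x_j-R_\alpha|}-\frac{6k}{r_j}-\frac{0.015}{r_j^2}.$$

The Coulomb charges here total at most $0.1/t+6k\le0.115/t$. Use (2) with $\kappa=0.02$, and apply Hardy's inequality to $-0.31\Delta_j$. The operator is then at least
$$-\tfrac16\Delta_j+\mu-t^{-2}+\tfrac1{16}r_j^{-2}.$$
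Multiplying by $t^2$, we have shown that
$$\sum_j\Big\{\frac{t^2}6\|\nabla_j(\chi_j\Phi)\|^2+\mathbb E\,F^2\Big[\Big(\mu t^2-1+\frac1{16u_j^2}\Big)\chi_j^2-\frac58\chi'(u_j)^2\Big]\Big\}\le28k\,t^2\,\mathbb E|\nabla F|^2.\tag{12}$$

### Step 5. The Pauli principle

We first check the one-variable inequality
$$A(u)+\Big(40+\frac1{16u^2}\Big)\chi(u)^2-\frac58\chi'(u)^2\ \ge\ w(u):=\min\{0.02,\ 0.3u^{-4}\}.\tag{13}$$
On $(0,5/4)$ we have $\frac58\chi'^2=10\chi^2+0.1$. For $u\ge1$, (13) follows from (11), since $0.3(4/5)^4>0.12$. For $u<1$ it suffices to show that
$$1.5125u^{-2}-1.38\le\Big(30+\frac1{16u^2}\Big)\chi^2.$$
In this range $\chi^2\ge\frac{\sinh^21}{100}e^{8(1-u)}\ge0.0138\,e^{8(1-u)}$. There are three cases.

- If $u\le\frac1{20}$, then $\chi^2/16>1.7$.
- If $\frac1{20}\le u\le\frac34$, then $u^2e^{8(1-u)}>4$, because this function is log-concave and exceeds $4$ at both endpoints. Hence $30\chi^2>1.6u^{-2}$.
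- If $u=1-v$ with $0\le v\le\frac14$, then $u^{-2}\le1+\frac{28}9v$. The left side is at most $0.14+5v<0.4(1+8v+32v^2)\le30\chi^2$.

Adding (10) and (12) and using (13), we get
$$\sum_j\Big\{\frac{t^2}6\|\nabla_j(\chi_j\Phi)\|^2+(\mu t^2-41)\|\chi_j\Phi\|^2\Big\}+\mathbb E\,F^2\Big[\sum_{j\in I}w(u_j)+\nu_t\Big]\le62k\,t^2\,\mathbb E|\nabla F|^2.$$

If $t\ge0.9s$, the first sum is nonnegative, because $\mu t^2\ge41$. For any $t$, the one-body density matrix of the antisymmetric function $\Phi$ is at most $\|\Phi\|^2$. After scaling, the first sum is therefore at least $-\|\Phi\|^2$ times
$$\operatorname{Tr}\Big[\chi\big(41+\tfrac16\Delta\big)_+\chi\Big]=\frac{q\,6^{3/2}\,41^{5/2}}{15\pi^2}\int_{\mathbb R^3}\chi(|x|)^2dx\le1069\,q\cdot2.71<3000\,q.$$
This is Berezin's trace bound. The integral was estimated using $\chi(u)\le\frac1{20}e^{5-4u}$. Thus
$$\mathbb E\,F_t^2\,\Gamma_t\le62k\,t^2\,\mathbb E|\nabla F_t|^2,\qquad\Gamma_t:=\sum_{j\in I}w(r_j/t)+\nu_t-3000q\,\mathbf 1_{\{t<0.9s\}}.\tag{14}$$

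### Step 6. The contradiction

Integrate (14) against $dt/t$ and use (9):
$$\mathbb E\int_0^{t_*}F_t^2\,\big(\Gamma_t-6200\cdot\mathbf 1_{\{L<3t_*\}}\big)\frac{dt}t\le0.\tag{15}$$
We show that the bracket is strictly positive wherever $F_t\ne0$.

*Case $L<3t_*$.* Here $|I|=k$, and the mean of the $u_j$ over $I$ is $L/t\le10/3$. The function $w$ lies above the line $0.00243(5-1.2u)$, which is the tangent to $0.3u^{-4}$ at $u=10/3$. Hence
$$\Gamma_t\ge0.00243k-3000q=6720q>6200.$$

*Case $L\ge3t_*$ and $t_*=s$.* Here $t>0.9s$, so $\Gamma_t>0$ because $w>0$.

*Case $L\ge3t_*$ and $t_*<s$.* Here $t>0.9t_*$. By (8), the nuclear charge within distance $25t/9$ of the origin is at least $0.09/t$. At those distances $Y_{3t}\ge2/(75t)$. Hence $\nu_t\ge0.0048k=19200q$, and again $\Gamma_t>0$.

This contradicts (15) and proves the proposition. ∎

## 4. A negative test charge

**Proposition 3.** *Let $0<R\le1/q$, and suppose $|y_0-R_\alpha|\ge R$ for all $\alpha$. Then for all $n\ge0$,*
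$$H_n-\phi_n(y_0)\ge E_{n+1}-10^9q^{-2}R^{-4}.$$

*Proof.* Take $y_0=0$. By continuity in $R$, we may assume that all $|R_\alpha|>R$. For $|y|<R$ put
$$h(y)=10^9q^{-2}R^4(R^2-|y|^2)^{-4}.$$
Let $m$ be the infimum of $\langle\Psi,(H_n-\phi_n(y))\Psi\rangle+h(y)$ over $|y|<R$ and normalized antisymmetric $\Psi$. It is finite, because $V$ is bounded on this ball. It suffices to show that $m\ge E_{n+1}$.

Choose $(y,\Psi)$ within $\varepsilon\le1/20$ of the infimum. Set
$$d=R^2-|y|^2,\qquad\ell=10\,h(y)^{-1/2}=10^{-7/2}qd^2/R^2\le10^{-7/2}d/R.$$
For $|z-y|\le\ell$ we have $R^2-|z|^2\ge0.99d$. Therefore
$$\Delta h(z)=10^9q^{-2}R^4\,\frac{24R^2+56|z|^2}{(R^2-|z|^2)^6}\le85\cdot10^9q^{-2}R^6d^{-6}\le2.7\,q\,\ell^{-3}.$$

Compare the value at $y$ with the mean over $|z-y|=\ell$, keeping $\Psi$ fixed. Since $V$ is harmonic in this ball and $\ell\le1$,
$$\mathbb E\sum_jY_\ell(|x_j-y|)\le\frac{\ell^2}6\cdot2.7q\ell^{-3}+\varepsilon\le\frac q{2\ell}.$$
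So the expected number of electrons in $B(y,\ell/2)$ is at most $q/2$. Hence, for some spin value $\sigma$, the probability that this ball contains an electron of spin $\sigma$ is at most $1/2$.

Let $r_\sigma$ be the distance from $y$ to the nearest electron of spin $\sigma$, with $r_\sigma=\infty$ if there is none. Put
$$\theta=\min\Big\{\frac\pi2,\ \frac{2\pi}\ell\Big(r_\sigma-\frac\ell4\Big)_+\Big\}.$$
Then $\|\Psi\sin\theta\|^2\ge\frac12$ and $\frac12\mathbb E|\nabla\theta|^2\le\pi^2/\ell^2$.

Apply the IMS formula for the partition $\sin^2\theta+\cos^2\theta=1$ to the nonnegative operator $H_n-\phi_n(y)+h(y)-m$. For $\Phi=\Psi\sin\theta/\|\Psi\sin\theta\|$, it gives
$$\langle\Phi,(H_n-\phi_n(y))\Phi\rangle\le m-h(y)+2\pi^2/\ell^2+2\varepsilon.$$

The state $\Phi$ has no electron of spin $\sigma$ in $B(y,\ell/4)$. Add one such electron in the Dirichlet ground state of this ball, and antisymmetrize. The supports are disjoint in position–spin space, so there are no exchange terms.

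The new electron has kinetic energy $8\pi^2/\ell^2$. By Newton's theorem, its potential energy is at most $-\langle\Phi,\phi_n(y)\Phi\rangle$. Since $h(y)=100/\ell^2$,
$$E_{n+1}\le m+(10\pi^2-100)/\ell^2+2\varepsilon\le m+2\varepsilon.$$
Let $\varepsilon\to0$. ∎

## 5. Proof of Theorem 1

### 5.1. The ionization energy

Let $N\ge Z$. We may assume that $E_N<E_{N-1}$. Let $\Psi$ be a ground state, with one-body density $\rho$.

As $\ell\to\infty$, the mean of $\mathbb E\,\phi_N(y)$ over $|y|=\ell$ is at most $\ell^{-1}\int_{|x|>\ell}\rho=o(\ell^{-2})$. By (4), the mean of $\mathbb E\,b_N(y)$ is at least $\ell^{-2}\,\mathbb P(|x_1|<\ell)$.

Hence $\langle\Psi,\mathcal H_N(y)\Psi\rangle<E_N$ for some $y$. By (5), this forces $E_{N-1}-E_N<6\mu\le C_q$. This proves (b).

### 5.2. An electrostatic lemma

We use classical potential theory [12]. Put $\mathcal C=\operatorname{cap}(K)$. Let $U$ be the potential of the equilibrium measure of $K$, which is carried by $\partial K$ and has mass $\mathcal C$. Every point of $K$ is regular, so $U$ is continuous and equals $1$ on $K$.

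Let $\Omega$ be the unbounded component of $\mathbb R^3\setminus K$. For $x\in\Omega$, let $P_x$ now denote the harmonic measure on $\partial\Omega$; its mass is $U(x)$. The Green function
$$g(x,x')=|x-x'|^{-1}-\int|z-x'|^{-1}dP_x(z)$$
is nonnegative and vanishes for $x'\notin\Omega$. On $\Omega$ it is symmetric and superharmonic in each variable. By symmetry, $|x|\,g(x,x')\to1-U(x')$ as $|x|\to\infty$.

Write $\delta(x)=\operatorname{dist}(x,K)$. Comparison with the nearest ball gives $U\ge a/(a+\delta)$. Together with the integral representation of $U$, this shows that wherever $U(x)\le\frac12$,
$$\delta U\ge a/2,\qquad|\nabla U|\le U/\delta,\qquad U(x')\ge\tfrac23U(x)\ \text{ for }|x'-x|\le\delta(x)/2.\tag{16}$$

**Lemma 4.** *Let $x_j$ be finitely many points with $U(x_j)\le\frac12$. Let $\omega_j\in[0,1]$ and $S=\sum\omega_j$. Then*
$$\sum_j\frac{\omega_j}{U(x_j)}\sum_{i\ne j}g(x_j,x_i)\ge\frac{S^2}{12\,\mathcal C}-\frac{4S}a.$$

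*Proof.* Spread the charge $\omega_j$ uniformly over the sphere of radius $\delta(x_j)/2$ about $x_j$. Call the total measure $\tau$, and let $G\tau$ be its Green potential. By superharmonicity and (16),
$$\int\frac{G\tau}U\,d\tau\le\frac32\sum_j\frac{\omega_j}{U(x_j)}\Big(\sum_{i\ne j}g(x_j,x_i)+\frac2{\delta(x_j)}\Big).$$
Since $2/(\delta U)\le4/a$, it remains to show that the left side is at least $S^2/(8\mathcal C)$.

By the mean value property, $T:=\int(1-U)\,d\tau\ge S/2$. For $v>0$, let $\tau_v$ be the restriction of $\tau$ to $\{G\tau\le vU\}$. Then $G\tau_v\le vU$ on the support of $\tau_v$. By the maximum principle, this holds throughout $\Omega$.

Multiplying by $|x|$ and letting $|x|\to\infty$ gives $\int(1-U)\,d\tau_v\le v\,\mathcal C$. Thus $\tau\{G\tau>vU\}\ge T-v\,\mathcal C$. Integrating over $0<v<T/\mathcal C$, we get
$$\int\frac{G\tau}U\,d\tau\ge\frac{T^2}{2\mathcal C}\ge\frac{S^2}{8\mathcal C}.\qquad∎$$

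### 5.3. The excess charge

Replace $N$ by the least $N'\ge N$ with $E_{N'+1}=E_{N'}$. If $N'>N$, then $E_{N'}<E_{N'-1}$, so $E_{N'}$ is again an eigenvalue. We may thus assume that $E_{N+1}=E_N$.

Let $\Psi$ be a normalized ground state with density $\rho$, and set
$$\Lambda=10^9q^{-2}a^{-4}=8.1\cdot10^{18}q^2.$$

**The mean potential.** Let $\bar\phi=V-\rho*|\cdot|^{-1}$. Propositions 2 and 3 give $\bar\phi\ge-\mu$ away from the nuclei, and $\bar\phi\le\Lambda$ on $\partial K$.

For $c\ge1$, the function $\min(1,cU)$ is the potential of a positive measure of mass $c\,\mathcal C$, and it equals $1$ at every nucleus. Integrating $\bar\phi$ against these measures gives
$$\int\rho\min(1,cU)\le Z+c\mu\,\mathcal C,\qquad\int\rho\,U\ge Z-\Lambda\,\mathcal C.\tag{17}$$
Taking $c=2$ and subtracting, we find
$$\int_{\{U\le1/2\}}\rho\,U\le(2\mu+\Lambda)\,\mathcal C.\tag{18}$$

**The distant electrons.** For $x_j\in\Omega$, the potential of the nuclei and the other electrons satisfies
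$$\phi_{N-1}(x_j)=\int\phi_{N-1}\,dP_{x_j}-\sum_{i\ne j}g(x_j,x_i).$$
Apply Proposition 3 under the integral. Use $H_{N-1}\ge E_N$ for the remaining fraction $1-U(x_j)$. This gives
$$H_N-E_N\ge-\tfrac12\Delta_j-\Lambda U(x_j)+\sum_{i\ne j}g(x_j,x_i)\tag{19}$$
on functions supported in $\{x_j\in\Omega\}$ and antisymmetric in the other variables.

For $p>0$, put $f=\min\{p,\ (U^{-1/2}-\sqrt2)_+\}$ and $\omega=f^2U\le1$. By (16),
$$|\nabla f|^2\le\frac{\mathbf 1_{\{U\le1/2\}}}{4U\delta^2}\le a^{-2}\,U\,\mathbf 1_{\{U\le1/2\}}.$$

Apply (3) with $f_j=f(x_j)$. Bound the left side from below using (19), Lemma 4 and Jensen's inequality. Bound the right side from above using (18). For $X=\mathcal C^{-1}\int\rho\,\omega$, the result is
$$\frac{X^2}{12}-\Big(\Lambda+\frac4a\Big)X\le\frac{2\mu+\Lambda}{2a^2}.$$
Hence
$$X\le12\Big(\Lambda+\frac4a\Big)+\frac{\sqrt{6(2\mu+\Lambda)}}a\le10^{20}q^2.$$
Letting $p\to\infty$, monotone convergence gives
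$$\int\rho\,\big(1-\sqrt{2U}\big)_+^2\le10^{20}q^2\,\mathcal C.$$
No decay of $\Psi$ was needed here, so ground states at threshold are covered.

**Conclusion.** Pointwise, $1\le\min(1,4U)+2(1-\sqrt{2U})_+^2$. Integrate this against $\rho$ and use (17) with $c=4$:
$$N\le Z+\big(4\mu+2\cdot10^{20}q^2\big)\,\mathcal C\le Z+C_q\operatorname{cap}(K).\qquad∎$$

## 6. A complement for moderate nuclear charge

Let $M=1$ and $q=2$. Define $\beta_3$ as the infimum of
$$\iint\frac{|x|^3+|y|^3}{2|x-y|}\,d\gamma(x)\,d\gamma(y)\Big/\int|x|^2d\gamma(x)$$
over radial probability measures $\gamma\in H^{-1}(\mathbb R^3)$ with finite second moment.

By [4, Theorem 4.2 and the last display in the proof of Proposition 2.5], strict binding with $Z\ge4$ implies
$$N\le\beta_3^{-1}Z+3.90Z^{1/3}+0.0134+0.184Z^{-1/3}+0.0196Z^{-2/3}<\beta_3^{-1}Z+4Z^{1/3}.$$
The bound (1) comes from a pointwise estimate of the kernel in $\beta_3$. Subtracting a positive definite kernel gives a better one.

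**Proposition 5.** *We have $\beta_3\ge10/11$. Hence, for $Z\ge4$, strict binding implies $N<1.1Z+4Z^{1/3}$.*

*Proof.* By Newton's theorem, the numerator minus $\frac{10}{11}$ times the denominator equals
$$\frac1{22}\iint|x||y|\,J\Big(\Big|\ln\frac{|x|}{|y|}\Big|\Big)\,d\gamma(x)\,d\gamma(y),\qquad J(v)=e^v+11e^{-2v}-10e^{-v}.$$

We have $J''\ge2$ on $[0,\infty)$, as one sees by treating $e^v\ge3$ and $e^v\le3$ separately. So for all $v,v_0\ge0$ and real $c$,
$$J(v)-cv\ge J(v_0)-cv_0-\tfrac14\big(J'(v_0)-c\big)^2.$$
For $(c,v_0)=(-3,\ln1.4)$ the right side exceeds $0.85$. For $(c,v_0)=(3,\ln2.5)$ it exceeds $-2.49$. Therefore
$$J(v)\ge3|v-0.56|-0.84\ge\Theta(v)\qquad(v\ge0),$$
where $\Theta$ is the $1.12$-periodic function that agrees with the middle expression on $[0,1.12]$.

The function $\Theta$ is an even triangle wave with mean zero and its maximum at $0$. Its Fourier coefficients are nonnegative, so it is positive definite. The double integral is thus nonnegative. ∎

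For $Z\le30$, the other explicit bound of [4], namely $N<1.2072Z+2.96Z^{1/3}$, remains smaller than this one.
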